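\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Ball}{\mathbb B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\ini}{\mathrm{in}}
\DeclareMathOperator{\divr}{div}

\title[The exact Obukhov--Corrsin range]{Scalar anomalous dissipation in the full Obukhov--Corrsin range and rigidity on the critical line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

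\begin{abstract}
For every $\beta\in(0,1)$ and $d\ge2$ we construct a divergence-free field in $C^\beta_{x,t}$ under which every $L^2$ datum dissipates anomalously, uniformly over all diffusivities. On each time interval a definite fraction of the remaining variance is lost. Solutions with H\"older data of exponent $\frac{1-\beta}2$ stay bounded in $C^0_tC^\alpha_x$ for every $\alpha<\frac{1-\beta}2$, and rough data acquire this regularity instantly. The vanishing diffusivity limit exists, and for generic data its dissipation measure has full support in space-time. We also prove that on the line $2\alpha+\beta=1$ weak solutions of the transport equation conserve energy. Hence anomalous dissipation is compatible with uniform H\"older bounds if and only if $2\alpha+\beta<1$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $d\ge2$ and let $u$ be a divergence-free vector field on $\T^d\times[0,1]$, where $\T=\R/\Z$. We study the passive scalar equation
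\begin{equation}\label{e:AD}
\partial_t\rho_\kappa+u\cdot\nabla\rho_\kappa=\kappa\Delta\rho_\kappa,\qquad \rho_\kappa(\cdot,0)=\rho_\ini .
\end{equation}
For bounded $u$ and $\rho_\ini\in L^2$ there is exactly one solution in the energy class, and it satisfies
\begin{equation}\label{e:energy}
\|\rho_\kappa(t)\|_2^2+2\kappa\int_s^t\|\nabla\rho_\kappa\|_2^2\,dt'=\|\rho_\kappa(s)\|_2^2 .
\end{equation}
The dissipation is called anomalous if the integral term does not tend to zero with $\kappa$. For $u\in C^\beta$, the theory of Obukhov and Corrsin \cite{Obu,Cor} predicts that this can coexist with $C^\alpha$ bounds independent of $\kappa$, up to the line $2\alpha+\beta=1$.

\subsection{Main result}
Our estimates involve the function
\[
W(r):=\exp\big(1+|\log r|^{5/6}\big),\qquad 0<r\le1,
\]
which grows more slowly than any power of $1/r$.

\begin{theorem}\label{t:main}
Let $0<\beta<1$ and $\alpha_*:=\frac{1-\beta}2$. Let $U$ be a smooth divergence-free field and let $\epsilon>0$. There are a divergence-free field $u$ with
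\[
\|u-U\|_{C^\beta(\T^d\times[0,1])}\le\epsilon
\]
and a constant $C$ with the following properties. In \textup{(i)} and \textup{(ii)}, $\kappa\in(0,1]$ and $0\le s<t\le1$ are arbitrary, $R:=(t-s)^{1/(1-\beta)}$ and $r:=|x-y|\le1$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item For every $\rho_\ini\in L^2$ with zero mean,
\begin{equation}\label{e:diss}
\kappa\int_s^t\|\nabla\rho_\kappa\|_2^2\,dt'\ge W(R)^{-C}R^2\,\|\rho_\kappa(s)\|_2^2 .
\end{equation}
\item For every $0<\alpha\le\alpha_*$ and $\rho_\ini\in C^\alpha$,
\begin{equation}\label{e:holder}
|\rho_\kappa(x,t)-\rho_\kappa(y,t)|\le W(r)^Cr^{\alpha}\,\|\rho_\ini\|_{C^\alpha}.
\end{equation}
For every $\rho_\ini\in L^2$ and $r\le R$,
\begin{equation}\label{e:smoothing}
|\rho_\kappa(x,t)-\rho_\kappa(y,t)|\le W(r)^C(r/R)^{\alpha_*}R^{-d/2}\,\|\rho_\kappa(s)\|_2 .
\end{equation}
\item For every $\rho_\ini\in L^2$, as $\kappa\to0$, the solutions $\rho_\kappa$ converge in $C([0,1];L^2)$ to a limit $\rho$. The measures $\kappa|\nabla\rho_\kappa|^2\,dx\,dt$ converge weakly on $\T^d\times(0,1)$ to a measure $\cD$.
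\item An open set $E\subset\T^d\times(0,1)$ has $\cD(E)=0$ if and only if $\nabla\rho=0$ in $E$. For all $\rho_\ini$ in a dense $G_\delta$ subset of $L^2$,
\[
\liminf_{\kappa\to0}\ \kappa\iint_E|\nabla\rho_\kappa|^2\,dx\,dt>0\qquad\text{for every nonempty open }E .
\]
\end{enumerate}
\end{theorem}

In particular $\sup_{\kappa,t}\|\rho_\kappa(t)\|_{C^\alpha}\le C_{\alpha,\alpha'}\|\rho_\ini\|_{C^{\alpha'}}$ whenever $\alpha<\min\{\alpha',\alpha_*\}$. The second theorem shows that the factor $W$ cannot be dropped from \eqref{e:holder} at $\alpha=\alpha_*$, for any field that dissipates.

\begin{theorem}\label{t:rigid}
Let $\alpha,\beta\in(0,1)$ with $2\alpha+\beta=1$, and let $p,m\in[1,\infty]$ with $\frac1p+\frac2m\le1$. Let $u\in L^p_tC^\beta_x$ be divergence-free.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item Let $\rho\in L^m_tC^\alpha_x$ be a weak solution of $\partial_t\rho+u\cdot\nabla\rho=0$, weakly continuous in time with values in $L^2$. Then $F(\rho)$ is a weak solution for every $F\in C^2$ with $F''$ bounded, and $\|\rho(t)\|_2$ is constant on $[0,1]$.
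\item Let $\kappa_n\to0$ and let $\rho_{\kappa_n}$ be weak solutions of \eqref{e:AD} with one datum $\rho_\ini\in L^2$, satisfying \eqref{e:energy} for $s=0$ at least with the sign $\le$. If they are bounded in $L^m_tC^\alpha_x$, then $\kappa_n\int_0^1\|\nabla\rho_{\kappa_n}\|_2^2\,dt\to0$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{c:iff}
Let $\alpha,\beta\in(0,1)$ and $\frac1p+\frac2m\le1$. There is a divergence-free $u\in L^p_tC^\beta_x$ for which the solutions of \eqref{e:AD}, for some datum and some sequence $\kappa_n\to0$, dissipate anomalously and remain bounded in $L^m_tC^\alpha_x$, if and only if $2\alpha+\beta<1$.
\end{corollary}

Theorem \ref{t:main} extends the main theorem of Burczak, Sz\'ekelyhidi and Wu \cite{BSW26}. That theorem treats $d=2$, $\beta<1/3$ and one sequence of diffusivities. It requires $\rho_\ini\in H^s$ with $s>\frac{1+\beta}2$ for the dissipation and $\rho_\ini\in H^{1+\alpha'}$ for the H\"older bound, and its dissipation constant depends on the datum. The bound \eqref{e:diss} holds for all $\kappa$, a strengthening which \cite{BSW26} singles out as hard to reach by its method. Part (iv) provides a field with the space-time homogeneity asked for in problem (P.1) of \cite{BSW26}. The freedom to choose $U$ gives the density asked for in (P.2).

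\subsection{Context}

\subsubsection{Optimal regularity}
Above the critical line, the commutator estimate of Constantin, E and Titi \cite{CET} excludes anomalous dissipation; see \cite{DEIJ,CCS}. On the line it only bounds the energy flux. We are not aware of an earlier result that decides this case.

Below the line, the first deterministic example of anomalous dissipation is due to Drivas, Elgindi, Iyer and Jeong \cite{DEIJ}. Colombo, Crippa and Sorella \cite{CCS} reached all exponents $2\alpha+\beta<1$ for one datum and $2\le m\le4$. Elgindi and Liss \cite{EL} did so for all smooth data and $m=2$. These examples dissipate at a single instant, which rules out H\"older bounds uniform in time.

Armstrong and Vicol \cite{AV} obtained dissipation spread out in time, for $\beta<1/3$, by iterated homogenization. They conjectured the uniform H\"older bound that was then proved in \cite{BSW26}. In \cite{BSW23} their scheme is combined with convex integration for the Euler equations.

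\subsubsection{Related works}
For every $\beta<1$, Hess-Childs and Rowan \cite{HCR1,HCR2} built fields that dissipate all data completely as $\kappa\to0$. The field of \cite{HCR2} also regularizes $L^2$ data to $L^2_tH^\sigma_x$ with a small $\sigma>0$, but its scalars are not uniformly H\"older continuous. The authors expect that some field regularizes up to the exponent $\frac{1-\beta}2$. Estimate \eqref{e:smoothing} gives every smaller exponent, pointwise at each positive time.

Fefferman and Mayboroda \cite{FM} proved Richardson dispersion and anomalous dissipation in expectation for a random $L^\infty_tC^\beta_x$ field with sweeping, for every $\beta<1$. For the same model De Lellis \cite{DL} bounded the expected $L^2_tH^\alpha_x$ norm when $2\alpha+\beta<1$. Our bounds are deterministic and hold in the supremum norm. Regularization results for white-in-time fields, and for random fields of negative regularity, can be found in \cite{Row} and \cite{ABK} and the references there.

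\subsubsection{Outlook}
Three points are not settled here. We show that some unbounded factor is needed in \eqref{e:holder} at $\alpha=\alpha_*$, but we do not determine its optimal size. The last assertion of (iv) is proved for generic data, not for all nonconstant data. Our fields are not claimed to solve the Euler equations, so that part of (P.2) remains open.

\subsection{Challenges and main ideas}
In \cite{AV,BSW26} each scale produces an eddy diffusivity inversely proportional to the one it receives from the finer scales. Such a recursion never forgets $\kappa$, and the ordering of time scales that it needs forces $\beta<1/3$. We use a different mechanism.

\subsubsection{Pulses and pauses}
A scale acts through short, strong shear pulses with period $1/\lambda_q$. Between two pulses only finer scales are active, and they remove almost all frequencies above $\lambda_q/2$. A $\lambda_q^{-1}$-periodic operator restricted to the remaining frequencies is a Fourier multiplier. The pulses therefore act as independent steps of a random walk, whose law does not depend on $\kappa$ to leading order. This is a rigorous form of the random phase approximation for kicked maps \cite{RW}, and no higher order correctors are needed. Alternating shears with different scales at different times go back, in this subject, to \cite{DEIJ,EL}.

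\subsubsection{Blocks carried by pulses}
To dissipate on every time interval, we let each pulse carry a copy of the construction at a much finer scale. Inserting fine scales in Lagrangian coordinates is an idea of \cite{AV}. In these coordinates the Laplacian has slowly varying coefficients, which we freeze locally. A pulse multiplies the gradient of the scalar by at most its shear strength $\Gamma_q$, and the next pause undoes this. The product of the $\Gamma_q$ gives the Obukhov--Corrsin exponent.

\subsubsection{The critical line}
Theorem \ref{t:rigid} is motivated by the following picture. Along trajectories a critical scalar is $\frac12$-H\"older in time, whereas a dissipating scalar behaves like a Brownian motion, which is not. The proof is Eulerian. Near a typical point, dissipation damps $e^{\lambda\rho}$ by a factor $e^{-c\lambda^2}$ after rescaling, while the H\"older bound keeps this quantity between $e^{-\lambda}$ and $e^{\lambda}$.

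\subsection{Notations}
We view functions on $\T^d$ as periodic functions on $\R^d$, and $\Ball_r(x)$ is a Euclidean ball. For an operator, $\|\cdot\|$ is the norm on $L^2(\T^d)$. We write $\Psi_*v:=(\nabla\Psi\,v)\circ\Psi^{-1}$ and $\|g\|_{1,\infty}:=\|g\|_\infty+\|\nabla g\|_\infty$. For $0<r\le1$ we set
\[
|e|_r:=\sup_x r^{-d/2}\|e\|_{L^2(\Ball_r(x))},\qquad
\cK_r(f):=\inf\big\{r\|g\|_{1,\infty}+|e|_r:\ f=g+e\big\}.
\]
Let $r'\le r$, and let $\Psi$ be a volume-preserving diffeomorphism with Lipschitz constant $L\ge1$. Covering by balls gives
\begin{equation}\label{e:norms}
\begin{gathered}
c\|e\|_2\le|e|_r\le Cr^{-d/2}\|e\|_2,\qquad |e\circ\Psi|_r\le CL^{d/2}|e|_r,\\
|e|_r\le C|e|_{r'},\qquad |e|_{r'}\le(r/r')^{d/2}|e|_r .
\end{gathered}
\end{equation}
Hence $\cK_r$ and $\cK_{r'}$ agree up to a factor $C(r/r')^{d/2}$, and $\cK_r(f\circ\Psi)\le CL^{d/2}\cK_r(f)$. The root mean square oscillation of $f$ on a ball of radius $r$ is at most $C\cK_r(f)$.

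In Sections \ref{s:field}--\ref{s:limit}, the constants $c,C>0$ depend only on $d$ and $\beta$ unless a subscript says otherwise. All levels satisfy $q\ge q_0$, where $q_0$ is large in terms of $d,\beta,U,\epsilon$. The symbols $\delta_q$ and $\varepsilon_q$ denote quantities bounded by $e^{-cq^{5/3}}$ and $e^{-cq^3}$ respectively, where $c$ may change from line to line.

\section{The vector field}\label{s:field}

By truncating its Fourier series we may assume that $U$ is a trigonometric polynomial in $x$. Its flow $\Phi(\cdot,t)$ is then real-analytic in $x$.

\subsection{Absolute parameters}
Set
\[
\lambda_q:=2^{q^2},\quad q^+:=q+\lceil q^{2/3}\rceil,\quad Z_q:=e^{q^{3/2}},\quad
T_q:=\lambda_q^{\beta-1}e^{3q^{5/3}},\quad \kappa_q:=\lambda_q^{-1-\beta}e^{-4q^{5/3}} .
\]
Let $N_q$ be the least multiple of $d$ with $N_q\ge T_q/T_{q+1}$, and put
\[
\ell_q:=q^2N_q^{-1/2}\lambda_{q-1}^{-1},\qquad \Gamma_q:=\ell_q\lambda_q .
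\]
Then $N_q=4^{(1-\beta)q+o(q)}$ and $\Gamma_q=2^{(1+\beta)q+o(q)}$, and $\Gamma_q$ is increasing. Since $2\log2=1.386\ldots$, we have
\begin{equation}\label{e:par}
e^{1.38q^{5/3}}\le\frac{\lambda_{q^+}}{\lambda_q}\le e^{1.4q^{5/3}},\qquad
\frac{T_{q^+}}{T_q}\le\delta_q,\qquad e^{Cq}Z_q\le Z_{q^+}\le Z_q^2 .
\end{equation}
We shall often use that $Z_q^C\delta_q$ is again of the form $\delta_q$, and that $\lambda_q^C\varepsilon_q$ is again of the form $\varepsilon_q$.

We need durations $\tau_q$ with
\begin{equation}\label{e:tau}
\tau_q=(N_q+1)\tau_{q+1}+N_q\tau_{q^+},\qquad T_q/4\le\tau_q\le2T_q,\qquad 1/\tau_{q_0}\in\mathbb N .
\end{equation}
Let $\sigma_{q_0}=T_{q_0}$ and $\sigma_{q+1}=\sigma_q/(N_q+1)$. As $\sum_qT_{q+1}/T_q$ is small, $T_q/2\le\sigma_q\le T_q$. By \eqref{e:par} the coefficients in
\[
x_q=1+\sum_{j\ge q}\frac{N_j\sigma_{j^+}}{\sigma_j}\,x_{j^+}
\]
have sum at most $1/2$, so there is a solution with $1\le x_q\le2$. We take $\tau_q=c_0\sigma_qx_q$ with a suitable $c_0\in[\frac12,1]$. Then $\kappa_q\tau_q\lambda_q^2\le2e^{-q^{5/3}}$. Since $\prod_{i=k}^{j-1}N_i\ge T_k/T_j$ and $(Cj^2)^j\le Z_j$, we also have
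\begin{equation}\label{e:product}
\prod_{i=k}^{j-1}(C\Gamma_i)\le Z_j\,\frac{\lambda_j}{\lambda_k}\Big(\frac{\tau_j}{\tau_k}\Big)^{1/2}\qquad(k\le j).
\end{equation}

\subsection{Construction of the vector field}
A \emph{block of level $q$} is a time interval $B=[s_B,t_B]$ of length $\tau_q$, obtained as follows. The blocks of level $q_0$ tile $[0,1]$. Using \eqref{e:tau}, each block $B$ of level $q$ is divided into consecutive \emph{children}
\[
B_0,\ K_1,\ B_1,\ \dots,\ K_{N_q},\ B_{N_q}.
\]
The $B_n$ are blocks of level $q+1$, called \emph{plain}. The $K_n$ are blocks of level $q^+$, called \emph{pulses of order $q$}. A \emph{plain descendant} of $B$ is $B$ itself or a block reached from $B$ through plain children only. The plain descendants of level $j$ have total length $\tau_qx_j/x_q\ge\tau_q/2$.

Fix a smooth nondecreasing $\eta:[0,1]\to[0,1]$ which vanishes near $0$ and satisfies $\eta(1-t)=1-\eta(t)$. Each pulse $K$ of order $q$ is given the following data:
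\begin{itemize}[leftmargin=*]
\item a direction $i\in\{1,\dots,d\}$, each direction being used $N_q/d$ times among the children of a block;
\item a profile $\eta_K(t)$, equal to either $\eta((t-s_K)/\tau_{q^+})$ or $1-\eta((t-s_K)/\tau_{q^+})$;
\item a phase $z_K\in\T$.
\end{itemize}
All estimates below are uniform in these choices. The phases will be fixed only in Section \ref{ss:phases}. With $x_{d+1}:=x_1$, define for $t\in K$
\[
\phi_K(x,t):=x+\ell_q\eta_K(t)\sin\big(2\pi(\lambda_qx_{i+1}+z_K)\big)e_i,\qquad v_K:=\partial_t\phi_K .
\]
The shear $\phi_K$ moves with the velocity field $v_K$. It and its inverse have Lipschitz constant at most $C\Gamma_q$, and it is the identity at one of the two endpoints of $K$.

Each block receives a \emph{frame} $\Phi_B(\cdot,t)$, $t\in B$. We set $\Phi_B=\Phi$ at level $q_0$, and for the children of $B$ we set $\Phi_{B_n}=\Phi_B$ and $\Phi_K=\Phi_B\circ\phi_K$. Writing $\widehat K$ for the parent of $K$, we define
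\begin{equation}\label{e:u}
u:=U+\sum_{K}u_K,\qquad u_K:=(\Phi_{\widehat K})_*v_K ,
\end{equation}
where $u_K$ is extended by zero outside $K$. The \emph{local field} $w_B$ of a block $B$ is the same sum over the pulses strictly inside $B$, with frames computed relative to $B$. Thus
\begin{equation}\label{e:w}
w_B=w_{B_n}\ \text{ on }B_n,\qquad w_B=v_K+(\phi_K)_*w_K\ \text{ on }K .
\end{equation}
On $B$ we have $u=V_B+(\Phi_B)_*w_B$, where $V_B:=\partial_t\Phi_B\circ\Phi_B^{-1}$.

\begin{lemma}\label{l:field}
The series above converge uniformly, and $\|u-U\|_{C^\beta_{x,t}}\le\sum_{q\ge q_0}e^{-q^{5/3}}$. If $B$ has level $q$, then $\Phi_B$, its frames relative to its ancestors, and their inverses have Lipschitz constant at most $Z_q$. The field $w_B$ is divergence-free and $\lambda_q^{-1}\Z^d$-periodic, has zero spatial mean, and satisfies
\begin{equation}\label{e:range}
\int_B\|w_B\|_\infty\,dt\le2N_q\ell_q\le e^{Cq}\lambda_q^{-1}.
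\end{equation}
\end{lemma}

\begin{proof}
Composition with $\phi_K$ costs a factor $e^{Cq}$ and raises the level from $q$ to $q^+$. So \eqref{e:par} gives by induction the Lipschitz bounds, together with $|\nabla^2\Phi_B|\le Z_q\lambda_q$. For a pulse of order $q$, \eqref{e:par} also gives
\[
\|v_K\|_\infty\le C\ell_q/\tau_{q^+}\le\lambda_q^{-\beta}e^{-1.5q^{5/3}},\qquad \tau_{q^+}^{-1}\le\lambda_q .
\]
Hence $\|u_K\|_\infty+\lambda_q^{-1}\|\nabla u_K\|_\infty\le Z_q^C\lambda_q^{-\beta}e^{-1.5q^{5/3}}$. The field $V=V_{\widehat K}$ is the sum of $U$ and at most one $u_{K'}$ of each lower order. Therefore $|V|+\lambda_q^{-1}|\nabla V|\le Z_q$. The identity
\[
\partial_tu_K+V\cdot\nabla u_K-u_K\cdot\nabla V=(\Phi_{\widehat K})_*\partial_tv_K
\]
now bounds $\lambda_q^{-1}\|\partial_tu_K\|_\infty$ by $Z_q^C\lambda_q^{-\beta}e^{-1.5q^{5/3}}$ as well. Pulses of equal order are disjoint. By interpolation, the sum of the $u_K$ of order $q$ has $C^\beta_{x,t}$ norm at most $e^{-q^{5/3}}$. The same bounds apply to $w_B$.

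The shears inside $B$ preserve volume and commute with translations by $\lambda_q^{-1}\Z^d$. If $w$ is divergence-free, then $\int\phi_*w=\int w+\int w\cdot\nabla(\phi-x)=\int w$. This proves the structural claims.

Let $\mathcal R_q$ be the supremum of the integral in \eqref{e:range} over blocks of level $q$. By \eqref{e:w},
\[
\mathcal R_q\le(N_q+1)\mathcal R_{q+1}+N_q\big(\ell_q+C\Gamma_q\mathcal R_{q^+}\big).
\]
We have $N_{q+1}\ell_{q+1}/\ell_q=4^{-\beta q+o(q)}$ and $\lambda_qN_{q^+}\ell_{q^+}\le\delta_q$. So \eqref{e:range} follows by downward induction when the pulses of order above some $J$ are removed. Then we let $J\to\infty$.
\end{proof}

\subsection{The equation on a block}

\begin{definition}
A smooth symmetric matrix field $a$ is \emph{$q$-admissible} if $Z_q^{-1}\le a\le Z_q$ and $|\nabla a|\le e^{-q^{5/3}}\lambda_q$. A \emph{system} on a block $B$ of level $q$ is an equation
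\begin{equation}\label{e:sys}
\partial_t\theta+w_B\cdot\nabla\theta=\kappa\divr(a\nabla\theta)
\end{equation}
with $q$-admissible $a$. Its propagator from $s_B$ to $t_B$ is denoted by $G_B$.
\end{definition}

A system on $B$ induces a system on each child. For a plain child this is clear. For a pulse, $\theta_K:=\theta\circ\phi_K$ solves \eqref{e:sys} with drift $w_K$ and matrix
\[
a_K=(\nabla\phi_K)^{-1}(a\circ\phi_K)(\nabla\phi_K)^{-T}.
\]
Its ellipticity constant is at most $e^{Cq}Z_q$, and $|\nabla a_K|\le e^{Cq}Z_q\lambda_q$. So $a_K$ is $q^+$-admissible by \eqref{e:par}. We write $\theta_{B'}$ for the solution induced on a descendant $B'$. In the same way, if $\rho$ solves \eqref{e:AD}, then $\theta_B:=\rho\circ\Phi_B$ solves a system on every block $B$.

The adjoint of a system becomes a system after reversing time. Indeed, reversal only changes the order of the children and exchanges the two profiles. So every estimate for systems also holds for their adjoints.

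\section{Energy and displacement estimates}

The propagators $P=P_{s,t}$ of \eqref{e:sys} preserve positivity, constants and integrals. They are given by $Pf(x)=\E f(X_s)$, where $X$ runs backwards from $X_t=x$ according to
\[
X_{t'}=x-\int_{t'}^t(w_B-\kappa\divr a)(X_\sigma,\sigma)\,d\sigma+\mathcal M_{t'} .
\]
Here $\mathcal M$ is a martingale in reversed time with covariance rate $2\kappa a$. The process is unique in law \cite{SV}, and it preserves Lebesgue measure.

\begin{lemma}\label{l:stab}
Let $P,\widetilde P$ be propagators with the same $\kappa$ and the same bounded divergence-free drift, and with matrices $a,\tilde a\ge Z^{-1}$. Then $\|P-\widetilde P\|\le Z\|a-\tilde a\|_\infty$. For fixed $\kappa$ and $a$, the map from the drift in $L^\infty$ to $P$ is continuous in operator norm.
\end{lemma}

\begin{proof}
Let $\theta$ solve the first equation with datum $f$. Let $\theta^*$ solve the adjoint of the second with final value $f^*$. Then
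\[
\langle(P-\widetilde P)f,f^*\rangle=\kappa\iint(\tilde a-a)\nabla\theta\cdot\nabla\theta^* .
\]
The energy identity gives $2\kappa\iint|\nabla\theta|^2\le Z\|f\|_2^2$, and likewise for $\theta^*$. This proves the first claim. For two drifts $w,\tilde w$, the right side above is replaced by $\iint\theta^*(\tilde w-w)\cdot\nabla\theta$.
\end{proof}

\begin{lemma}\label{l:disp}
Let $P$ be the propagator of a system between two times of a block of level $q$, and let $\kappa\le\kappa_q$. Then $\mathbb P(\sup|X-x|\ge Z_q/\lambda_q)\le\varepsilon_q$. Moreover, for $\lambda_q^{-1}\le r\le1$,
\[
\|Pg-g\|_\infty\le Z_q\lambda_q^{-1}\|\nabla g\|_\infty,\qquad |Pe|_r\le Z_q^C|e|_r,\qquad \cK_r(Pf)\le Z_q^C\cK_r(f).
\]
\end{lemma}

\begin{proof}
By \eqref{e:range}, the drift moves $X$ by at most $e^{Cq}/\lambda_q$. The quadratic variation of $\mathcal M$ is at most $C\kappa Z_q\tau_q\le\lambda_q^{-2}$. The Gaussian tail bound for $\mathcal M$ gives the first two claims.

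Let $\mathcal E$ be the event that $\sup|X-x|\ge Z_q/\lambda_q$. The Cauchy--Schwarz inequality and the invariance of Lebesgue measure give
\begin{equation}\label{e:exit}
\big\|\E[e(X_s)\mathbf 1_{\mathcal E}]\big\|_2\le\varepsilon_q\|e\|_2 .
\end{equation}
Hence $\|Pe\|_{L^2(\Ball_r(x))}\le C\|e\|_{L^2(\Ball_{2Z_qr}(x))}+\varepsilon_q\|e\|_2$, which gives the bound on $|Pe|_r$. For the last claim write $P(g+e)=g+(Pg-g)+Pe$.
\end{proof}

\section{Homogenization on a single block}

\subsection{Main result of this section}
Let $B$ have level $q$. A pulse is \emph{visible} in $B$ if its parent is a plain descendant of $B$. There are at most $N_j\tau_q/\tau_j$ visible pulses of order $j$. For $0\le n\le N_q$, let $\mu_{B,n}$ be the law of
\[
\sum_K\ell_{j(K)}\sin(2\pi\zeta_K)\,e_{i(K)} .
\]
The sum runs over the visible pulses that precede the end of $B_n$. Here $j(K)$ and $i(K)$ are the order and direction of $K$, and the $\zeta_K$ are independent and uniform on $\T$. By the recursion used for \eqref{e:range}, this law is supported in $\Ball_{Z_q/\lambda_q}(0)$. It does not depend on $\kappa$, $a$ or the phases.

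We identify a probability measure $\mu$ with the operator $f\mapsto\int f(\cdot+y)\,\mu(dy)$. Its Fourier multiplier is $\hat\mu(\xi)=\int e^{2\pi i\xi\cdot y}\mu(dy)$. Let $\Pi_j$ be the projection onto the frequencies $|\xi|_\infty<\lambda_j/2$.

A pulse of order $j$ and direction $i$ contributes the Bessel factor $J_0(2\pi\ell_j\xi_i)$ to $\hat\mu_{B,n}$. Since $|J_0(x)|\le1-c\min\{x^2,1\}$ and $\ell_j\lambda_{j-1}=j^2N_j^{-1/2}\le1$,
\begin{equation}\label{e:bessel}
|J_0(2\pi\ell_j\xi_i)|\le1-cj^4/N_j\qquad\text{if }|\xi_i|\ge\lambda_{j-1}/2 .
\end{equation}
The block $B_0$ has $N_{q+1}/d$ pulses in each direction among its children. Therefore
\begin{equation}\label{e:mudecay}
\|\mu_{B,n}(1-\Pi_q)\|\le\varepsilon_q .
\end{equation}

\begin{proposition}\label{p:block}
Consider a system on a block $B$ of level $q$, with $\kappa\le\kappa_q$. Let $P_n$ be its propagator from $s_B$ to the end of $B_n$, and let $r=\lambda_q^{-1}$. Then
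\[
\|P_n-\mu_{B,n}\|\le\delta_q,\qquad |(P_n-\mu_{B,n})f|_r\le\delta_q\,\cK_r(f).
\]
\end{proposition}

\subsection{Coefficients constant in space}
We first prove the operator norm bound when $a=a(t)$. By Lemma \ref{l:stab} we may remove all pulses of order above $J$, provided the bound is uniform for large $J$.

\medskip\noindent\emph{Step 1: one pulse.}
Let $K$ be a visible pulse of order $j\le J$ and direction $i$. Run $X$ backwards across $K$, in the coordinates of $B$, starting from a uniformly distributed point $X_{t_K}$. Put
\[
Y_K:=X_{s_K}-X_{t_K},\qquad Y_K^0:=-\int_Kv_K(X_{t_K},t)\,dt .
\]
Then $Y^0_K$ has the law of $\ell_j\sin(2\pi\zeta)e_i$. Also $\E Y_K=0$, because $X_t$ is uniform at each time and the drift has zero mean.

Let $\Xi:=\int_K\|(\phi_K)_*w_K\|_\infty\,dt+\sup|\mathcal M|$. The field $v_K$ depends only on $x_{i+1}$ and does not move this coordinate. So this coordinate of $X$ changes by at most $\Xi$, and $|Y_K-Y_K^0|\le(1+2\pi\Gamma_j)\,\Xi$. By \eqref{e:range} and \eqref{e:par},
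\begin{equation}\label{e:pulse}
\E|Y_K-Y_K^0|^2\le e^{Cj}\big(\lambda_{j^+}^{-2}+\kappa Z_j\tau_{j^+}\big)\le\delta_j\big(\lambda_j^{-2}+\kappa\tau_j\big).
\end{equation}

Let $S_K$ be the propagator across $K$ in the coordinates of $B$, and let $\nu_K$ be the law of $Y_K$. The operator $S_K$ commutes with translations by $\lambda_j^{-1}\Z^d$. Hence it couples only frequencies that differ by an element of $\lambda_j\Z^d$. Two distinct frequencies retained by $\Pi_j$ never do. The diagonal entries of $S_K$ in the Fourier basis are $\hat\nu_K(\xi)$, so
\begin{equation}\label{e:diag}
\Pi_jS_K\Pi_j=\Pi_j\nu_K .
\end{equation}

\medskip\noindent\emph{Step 2: the pulses are independent.}
On a plain descendant $B'$ of level $J+1$ the drift vanishes, so $G_{B'}$ is a Gaussian convolution $\nu_{B'}$. For a plain descendant $B'$ of level $j\le J$, let $\nu_{B'}$ be the convolution of the measures $\nu$ of all its children. We claim that, for $J$ large and $q\le j\le J+1$,
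\begin{equation}\label{e:claim}
\|\nu_{B'}(1-\Pi_{j-1})\|\le e^{-j^3},\qquad \|G_{B'}-\nu_{B'}\|\le e^{-j^3}.
\end{equation}
We argue by downward induction on $j$. For the first bound, fix $\xi$ with $|\xi|_\infty\ge\lambda_{j-1}/2$.

Suppose that $\kappa\tau_j\lambda_{j-1}^2\ge Z_j^2$. This is the case for $j=J+1$ when $J$ is large. The plain descendants of level $J+1$ fill at least half of $B'$. So $\nu_{B'}$ has a Gaussian factor with covariance at least $\kappa\tau_j/Z_j$, and $|\hat\nu_{B'}(\xi)|\le e^{-cZ_j}\le e^{-j^3}$.

Suppose instead that $\kappa\tau_j\lambda_{j-1}^2<Z_j^2$. If $|\xi|_\infty\ge\lambda_j/2$, we use the induction hypothesis for the first child. Otherwise pick $i$ with $|\xi_i|\ge\lambda_{j-1}/2$. For the pulses among the children of $B'$, \eqref{e:pulse} now gives $\E|Y_K-Y_K^0|\le\delta_j/\lambda_j$. By \eqref{e:bessel}, each of the $N_j/d$ pulses with direction $i$ has
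\[
|\hat\nu_K(\xi)|\le1-cj^4/N_j+\delta_j\le1-cj^4/(2N_j).
\]
The product of these factors is at most $e^{-cj^4}\le e^{-j^3}$.

The second bound in \eqref{e:claim} is trivial for $j=J+1$. For $j\le J$ write
\[
G_{B'}=G_{B'_{N_j}}S_{K_{N_j}}\cdots G_{B'_1}S_{K_1}G_{B'_0}.
\]
All factors are contractions. Replace each $G_{B'_n}$ by $\Pi_j\nu_{B'_n}\Pi_j$, at the cost $2e^{-(j+1)^3}$. By \eqref{e:diag} the product becomes $\Pi_j\nu_{B'}$. Removing $\Pi_j$ costs another $e^{-(j+1)^3}$. The total error is $(2N_j+3)e^{-(j+1)^3}\le e^{-j^3}$, which proves \eqref{e:claim}.

The same computation applies to $P_n$. If $\nu$ is the convolution of the measures of $B_0,K_1,\dots,B_n$, it gives $\|P_n-\nu\|\le\varepsilon_q$ and $\|\nu(1-\Pi_q)\|\le\varepsilon_q$.

\medskip\noindent\emph{Step 3: the law does not depend on $\kappa$.}
The measure $\nu$ is the law of a sum of independent copies of the $Y_K$ and of Gaussian vectors. Couple $\nu$ with $\mu_{B,n}$ by taking the pairs $(Y_K,Y^0_K)$ independent for different $K$. All summands are centred. So by \eqref{e:pulse} the mean square distance of this coupling is at most
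\[
\sum_{j\ge q}N_j\frac{\tau_q}{\tau_j}\,\delta_j\big(\lambda_j^{-2}+\kappa\tau_j\big)+C\kappa Z_q\tau_q+\sum_{j>J}N_j\frac{\tau_q}{\tau_j}\ell_j^2 .
\]
We have $\lambda_q^2\tau_q\le C\lambda_j^2\tau_j$ and $\kappa\le\kappa_q$. Hence this is at most $\delta_q\lambda_q^{-2}$ for large $J$. It follows that $\|(\nu-\mu_{B,n})\Pi_q\|\le\delta_q$. Together with \eqref{e:mudecay} and Step 2, this gives $\|P_n-\mu_{B,n}\|\le\delta_q$.

\subsection{Freezing the coefficients}
Let $a$ be any $q$-admissible matrix. Fix $x_0$ and let $D=\Ball_{Z_qr}(x_0)$. Let $0\le\chi\le1$ be a smooth periodic cutoff, equal to $1$ on $2D$ and supported in the translates of $3D$. Put
\[
a_0(t):=a(x_0,t),\qquad \tilde a:=a_0+\chi(a-a_0).
\]
Then $\tilde a\ge Z_q^{-1}$ and $\|\tilde a-a_0\|_\infty\le CZ_qe^{-q^{5/3}}$. By Lemma \ref{l:stab} and the previous subsection, the propagator $\widetilde P_n$ with matrix $\tilde a$ satisfies $\|\widetilde P_n-\mu_{B,n}\|\le\delta_q$.

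The processes with matrices $a$ and $\tilde a$, started in $D$, have the same law until they leave $2D$. By Lemma \ref{l:disp} they leave with probability at most $\varepsilon_q$. The argument for \eqref{e:exit} then gives
\[
\|P_nf-\widetilde P_n(f\mathbf 1_{2D})\|_{L^2(D)}\le\varepsilon_q\|f\|_2 .
\]
On $D$ we also have $\mu_{B,n}f=\mu_{B,n}(f\mathbf 1_{2D})$. Therefore
\begin{equation}\label{e:local}
\|(P_n-\mu_{B,n})f\|_{L^2(D)}\le\delta_q\|f\|_{L^2(2D)}+\varepsilon_q\|f\|_2 .
\end{equation}
Square this and sum over a cover of $\T^d$ by at most $\lambda_q^d$ such balls with bounded overlap. This gives the first bound of Proposition \ref{p:block}.

For the second bound, let $f=g+e$ with $r\|g\|_{1,\infty}+|e|_r\le2\cK_r(f)$. The operator $P_n-\mu_{B,n}$ annihilates constants, so we may apply \eqref{e:local} to $f-g(x_0)$. We conclude with the bounds
\[
\|f-g(x_0)\|_{L^2(2D)}\le Z_q^Cr^{d/2}\cK_r(f),\qquad \|f-g(x_0)\|_2\le Cr^{-1}\cK_r(f).
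\tag*{\qed}
\]

\section{Propagation of regularity across scales}

\subsection{Main result of this section}

\begin{proposition}\label{p:reg}
Let $q_0\le k\le j$ and $\kappa\le\kappa_{j^+}$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item If $\rho$ solves the equation in \eqref{e:AD} on $[t-4\tau_k,t]\subset[0,1]$, then
\[
\cK_{1/\lambda_j}(\rho(t))\le Z_j^C\Big(\frac{\tau_j}{\tau_k}\Big)^{1/2}\sup_{t-4\tau_k\le t'\le t}\cK_{1/\lambda_k}(\rho(t')).
\]
\item If $\theta$ solves a system on a block of level $k$ with initial value $f$, then at all times $t$ of that block
\[
\cK_{1/\lambda_j}(\theta(t))\le C_kZ_j^C\tau_j^{1/2}\|f\|_{1,\infty}.
\]
\end{enumerate}
\end{proposition}

We call $[0,1]$ in case (a), and the given block in case (b), the \emph{root}. All blocks in this section lie in the root. For a block $B$ of level $j$ put
\[
A(B):=\lambda_j\,\cK_{1/\lambda_j}\big(\theta_B(s_B)\big).
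\]

\subsection{One step}

\begin{lemma}\label{l:pred}
Let $B$ have level $j+1>k$, and suppose that it starts later than the root. There are a block $B^-$ of level $j$ with $0<s_B-s_{B^-}\le2\tau_j$, and a plain child $B'$ of $B^-$, such that $\theta_B(s_B)$ is obtained from $\theta_{B'}(t_{B'})$ in one of two ways:
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=*]
\item by composition with the identity or with a shear of Lipschitz constant at most $C\Gamma_j$;
\item by evolution across one pulse $K$ of order $q$, where $q\le j<q^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B^*$ be the largest block that starts at $s_B$. Then $B$ is reached from $B^*$ through first children, so the two have the same frame. By the \emph{last descendants} of a block we mean the block itself and those reached from it through last children. They have every level from that of the block on, and they share its frame and its final time.

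If $B^*$ has level $q_0$, let $B^-$ and $B'$ be the last descendants of levels $j$ and $j+1$ of the preceding block. This is case (1). Otherwise $B^*$ is a child, but not the first child, of a block of some level $q\le j$. There are three possibilities.
\begin{itemize}[leftmargin=*]
\item $B^*$ is a pulse. Then $q+1<q^+\le j+1$. Take the last descendants of levels $j$ and $j+1$ of the preceding plain sibling. This is case (1).
\item $B^*$ is plain and the preceding pulse $K$ has $q^+\le j$. Take the last descendants of $K$ of levels $j$ and $j+1$. This is case (1).
\item $B^*$ is plain and the preceding pulse $K$ has $q^+>j$. Let $B'$ be the last descendant of level $j+1$ of the plain sibling preceding $K$, and let $B^-$ be the parent of $B'$. This is case (2).\qedhere
\end{itemize}
\end{proof}

\begin{lemma}\label{l:step}
In the situation of Lemma \ref{l:pred}, if $\kappa\le\kappa_{j^+}$, then $A(B)\le C\Gamma_jA(B^-)$.
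\end{lemma}

\begin{proof}
Let $r=\lambda_j^{-1}$ and $A=A(B^-)$. Write $\theta_{B^-}(s_{B^-})=g_0+e_0$ with $\|g_0\|_{1,\infty}+r^{-1}|e_0|_r\le2A$. Let $\mu$ be the measure of Proposition \ref{p:block} for $B^-$ and its child $B'$. Let $\Lambda$ be the Fourier multiplier $\psi(r\xi)$, where $\psi\in C_c^\infty(\R^d;[0,1])$ is even and equals $1$ on $[-\frac12,\frac12]^d$.

The kernel of $\Lambda$ is a Schwartz function at scale $r$, so $\|\Lambda e_0\|_{1,\infty}\le Cr^{-1}|e_0|_r$. By \eqref{e:mudecay} and \eqref{e:norms}, $|\mu(1-\Lambda)e_0|_r\le\varepsilon_j|e_0|_r$. Proposition \ref{p:block} thus gives
\[
\theta_{B'}(t_{B'})=g+e,\qquad g:=\mu(g_0+\Lambda e_0),\qquad \|g\|_{1,\infty}\le CA,\qquad |e|_r\le\delta_jrA .
\]
We claim that
\begin{equation}\label{e:after}
\theta_B(s_B)=g'+e',\qquad \|g'\|_{1,\infty}\le C\Gamma_jA,\qquad |e'|_r\le\delta_jrA .
\end{equation}
In case (1) this follows from \eqref{e:norms}.

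In case (2), put $\phi_0=\phi_K(\cdot,s_K)$ and $\phi_1=\phi_K(\cdot,t_K)$. Then
\[
\theta_B(s_B)=\big(G_K[(g+e)\circ\phi_0]\big)\circ\phi_1^{-1}.
\]
Let $\mu_K$ be the measure that approximates $G_K$ in Proposition \ref{p:block}, which applies since $q^+\le j^+$. Set $g':=(\mu_K[g\circ\phi_0])\circ\phi_1^{-1}$. One of $\phi_0,\phi_1$ is the identity, so $\|g'\|_{1,\infty}\le C\Gamma_jA$. Since $q^+>j$,
\[
|(G_K-\mu_K)[g\circ\phi_0]|_r\le C\delta_{q^+}\lambda_{q^+}^{-1}\Gamma_jA\le\delta_jrA .
\]
Lemma \ref{l:disp} and $Z_{q^+}\le Z_j^2$ give $|G_K[e\circ\phi_0]|_r\le Z_j^C|e|_r\le\delta_jrA$. Composition with $\phi_1^{-1}$ costs at most $Z_j$, and \eqref{e:after} follows.

Finally, $\lambda_{j+1}|e'|_{1/\lambda_{j+1}}\le(\lambda_{j+1}/\lambda_j)^{1+d/2}\delta_jA\le A$.
\end{proof}

\subsection{Proof of Proposition \ref{p:reg}}
Write $\theta$ for the solution on the root, so that $\theta=\rho$ in case (a). We first find a block $B$ of level $j$ with
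\begin{equation}\label{e:alltimes}
t-2\tau_j\le s_B\le t,\qquad \cK_{1/\lambda_j}(\theta(t))\le Z_j^C\lambda_j^{-1}A(B).
\end{equation}
If $t$ lies in a block $B$ of level $j$, this follows from Lemma \ref{l:disp} and a change of frame. Otherwise $t$ lies in a pulse $K$ of order $q$ with $q<j<q^+$. Let $B$ be the last descendant of level $j$ of the sibling preceding $K$. Apply Lemma \ref{l:disp} first on $B$ and then on $K$. Each change of frame has Lipschitz constant at most $Z_{q^+}\le Z_j^2$, so \eqref{e:alltimes} holds again.

Now pass from $B$ to $B^-$ repeatedly, using Lemma \ref{l:step} and \eqref{e:product}.

In case (a), all blocks obtained down to level $k$ start after $t-3\tau_k>0$. So the process reaches a block $\widetilde B$ of level $k$. For this block $A(\widetilde B)\le Z_k^C\lambda_k\cK_{1/\lambda_k}(\rho(s_{\widetilde B}))$, and (a) follows.

In case (b), we stop at the first block $\widetilde B$ that starts together with the root. There $A(\widetilde B)\le\|f\|_{1,\infty}$, and (b) follows. \qed

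\section{The limit of vanishing diffusivity}\label{s:limit}

\begin{proposition}\label{p:limit}
For every block $B$ there is an operator $G_B^0$, depending only on the pulses strictly inside $B$, such that $\|G_B-G^0_B\|\to0$ as $\kappa\to0$. The convergence is uniform over the admissible matrices $a$ and over the phases.
\end{proposition}

\begin{proof}
Let $B$ have level $k$. Take two systems on $B$ with the same drift and with parameters $(\kappa,a)$ and $(\tilde\kappa,\tilde a)$. We mark the propagators of the second with a tilde. Fix trigonometric polynomials $f,f^*$. Let $\theta$ solve the first system with initial value $f$, and let $\theta^*$ solve the adjoint of the second with final value $f^*$.

Fix a large $J$. The maximal blocks $B'\subset B$ of level at least $J$ form a finite partition of $B$. Frames preserve volume, so telescoping $\langle\theta,\theta^*\rangle$ gives
\begin{equation}\label{e:tele}
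\langle(G_B-\widetilde G_B)f,f^*\rangle=\sum_{B'}\big\langle H_{B'}\theta_{B'}(s_{B'}),\theta^*_{B'}(t_{B'})\big\rangle,\qquad H_{B'}:=G_{B'}-\widetilde G_{B'} .
\end{equation}
Below, $o(1)$ refers to $\kappa,\tilde\kappa\to0$ with $J$ fixed. It is uniform in $a,\tilde a$ and the phases.

Let $B'$ have level $j$. Put $i:=j-\lceil j^{3/5}\rceil$ and $\gamma:=\lambda_i/\lambda_j$, so that $e^{-2j^{8/5}}\le\gamma\le e^{-j^{8/5}}$. Apply Proposition \ref{p:reg}(b) at level $i$ to $\theta$ and, after time reversal, to $\theta^*$. Changing frames, we obtain $\theta_{B'}(s_{B'})=g+e$ and $\theta^*_{B'}(t_{B'})=g^*+e^*$, with
\[
\|g\|_{1,\infty}+\|g^*\|_{1,\infty}\le\lambda_iM,\qquad \|e\|_2+\|e^*\|_2\le M,\qquad M^2\le C_{k,f,f^*}Z_j^C\tau_j\gamma^{\beta-1}.
\]
Here we used $\tau_i\le C\tau_j\gamma^{\beta-1}$.

Write $H=H_{B'}$. Proposition \ref{p:block} approximates both propagators by the same measure, so $|\langle He,e^*\rangle|\le\delta_jM^2$. Lemma \ref{l:disp}, for the systems and for their adjoints, gives
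\[
|\langle Hg,e^*\rangle|+|\langle He,g^*\rangle|\le4Z_j\gamma M^2 .
\]
For the remaining term, let $\vartheta$ and $\tilde\vartheta$ solve the two systems on $B'$ with initial value $g$. Test the equations with $g^*$. By the energy identity the diffusion terms are $O(\sqrt\kappa+\sqrt{\tilde\kappa})$. Hence Lemma \ref{l:disp} and \eqref{e:range} give
\[
|\langle Hg,g^*\rangle|\le\Big|\int_{B'}\langle\vartheta-\tilde\vartheta,w_{B'}\cdot\nabla g^*\rangle\,dt\Big|+o(1)\le2Z_j^2\gamma^2M^2+o(1).
\]
Since $\frac32<\frac85<\frac53$, the term of $B'$ in \eqref{e:tele} is at most
\[
C_{k,f,f^*}Z_j^C\tau_j\big(\delta_j\gamma^{-1}+\gamma^\beta\big)+o(1)\le C_{k,f,f^*}\,\tau_je^{-cJ^{8/5}}+o(1).
\]
The lengths $\tau_j$ add up to $\tau_k$. Letting $\kappa,\tilde\kappa\to0$ and then $J\to\infty$, we see that $\langle(G_B-\widetilde G_B)f,f^*\rangle\to0$ uniformly.

For each $j>k$, the block $B$ begins and ends with plain descendants of level $j$. So Proposition \ref{p:block} and \eqref{e:mudecay} give $\|G_B-\Pi_jG_B\Pi_j\|\le\delta_j$ for $\kappa\le\kappa_j$. Since $\Pi_j$ has finite rank, $\|G_B-\widetilde G_B\|\to0$ uniformly.
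\end{proof}

\section{Proof of the main result}

We now fix $q_0$, and constants may depend on it. Lemma \ref{l:field} gives $\|u-U\|_{C^\beta}\le\epsilon$. In this section $P_{s,t}$ is the propagator of \eqref{e:AD}.

\subsection{The modulus of continuity}

\begin{proposition}\label{p:modulus}
Let $\kappa\in(0,1]$, and let $\rho$ solve the equation in \eqref{e:AD} on $[s,t]$. Put $R=(t-s)^{1/(1-\beta)}$ and $\Omega=\sup_{s\le t'\le t}\cK_R(\rho(t'))$. Then, for $r=|x-y|\le R$,
\[
|\rho(x,t)-\rho(y,t)|\le W(r)^C(r/R)^{\alpha_*}\,\Omega .
\]
\end{proposition}

\begin{proof}
Let $r_\kappa:=\kappa^{1/(1+\beta)}$ be the dissipative scale.

\medskip\noindent\emph{Step 1: the inertial range.}
We claim that
\begin{equation}\label{e:inertial}
\cK_r(\rho(t'))\le W(r)^C(r/R)^{\alpha_*}\Omega\qquad\text{for } r_\kappa\le r\le R,\quad \tfrac{s+t}2\le t'\le t .
\end{equation}
Let $k\ge q_0$ be minimal with $8\tau_k\le t-s$. Let $j\ge q_0$ be maximal with $\kappa_{j^+}\ge r^{1+\beta}$. We have
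\[
\tau_q=\lambda_q^{\beta-1}e^{O(q^{5/3})},\qquad \kappa_{q^+}=\lambda_q^{-1-\beta}e^{O(q^{5/3})},\qquad q^{5/3}=C(\log\lambda_q)^{5/6}.
\]
Therefore $\lambda_kR$ and $\lambda_jr$ both lie between $W(r)^{-C}$ and $W(r)^C$. If $j<k$, or if no such $j$ exists, then $R/r\le W(r)^C$, and \eqref{e:inertial} follows from \eqref{e:norms}. Otherwise $\kappa\le r^{1+\beta}\le\kappa_{j^+}$. Then \eqref{e:inertial} follows from Proposition \ref{p:reg}(a) and \eqref{e:norms}.

\medskip\noindent\emph{Step 2: the dissipative range.}
Let $r_1:=\min\{r_\kappa,R\}$ and $h:=r_1^2/\kappa$, so that $h\le t-s$. Let $\gamma$ be an integral curve of $u$ with $\gamma(t)=x$. The function
\[
\vartheta(y,\sigma):=\rho\big(\gamma(t+h\sigma)+r_1y,\ t+h\sigma\big)
\]
solves $\partial_\sigma\vartheta+b\cdot\nabla\vartheta=\Delta\vartheta$ in $Q:=\Ball_1(0)\times[-\frac12,0]$. Here $\divr b=0$ and $|b|\le Cr_1^{1+\beta}/\kappa\le C$.

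The oscillation of $\vartheta(\cdot,\sigma)$ in $L^2(\Ball_1)$ is at most
\[
\omega:=W(r_1)^C(r_1/R)^{\alpha_*}\Omega .
\]
This follows from \eqref{e:inertial}, or from the definition of $\Omega$ if $r_1=R$. Take a bump function $\chi$ in $\Ball_1$ with integral one, and put $c(\sigma)=\int\vartheta\chi$. Then $c'=\int(\vartheta-c)(b\cdot\nabla\chi+\Delta\chi)$, so $|c'|\le C\omega$. Hence $\|\vartheta-c(0)\|_{L^2(Q)}\le C\omega$.

The interior gradient estimate for the heat equation with bounded drift \cite[Chapters VI--VII]{Lie} states that $|\nabla\vartheta(0,0)|\le C\|\vartheta-c(0)\|_{L^2(Q)}$. Therefore $\|\nabla\rho(t)\|_\infty\le C\omega/r_1$.

\medskip\noindent\emph{Step 3: summation.}
By Steps 1 and 2, for every $r\le R$ the mean oscillation of $\rho(t)$ on balls of radius $r$ is at most $W(r)^C(r/R)^{\alpha_*}\Omega$. We sum these bounds over dyadic radii, as in Campanato's characterization of H\"older spaces. The sum converges because $W(2^{-n}r)\le W(r)e^{n^{5/6}}$.
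\end{proof}

\subsection{Proof of (ii)}
For $L^2$ data, $\Omega\le CR^{-d/2}\|\rho_\kappa(s)\|_2$. This gives \eqref{e:smoothing}.

For $C^\alpha$ data take $s=0$. Drive two backward trajectories by the same Brownian motion. Their distance $\Delta$ satisfies $|\dot\Delta|\le C\Delta^\beta$. (One may mollify $u$ first and then use Lemma \ref{l:stab}.) Hence
\[
|\rho_\kappa(x,t')-\rho_\kappa(y,t')|\le C(|x-y|+R)^\alpha\|\rho_\ini\|_{C^\alpha}\qquad(t'\le t).
\]
This is \eqref{e:holder} for $r\ge R$. Mollifying at scale $R$, it also gives $\Omega\le CR^\alpha\|\rho_\ini\|_{C^\alpha}$. Since $(r/R)^{\alpha_*}R^\alpha\le r^\alpha$ for $r\le R$, Proposition \ref{p:modulus} completes the proof.

\subsection{Proof of (i)}
Let $p_x$ be the density of $X_s$ given $X_t=x$. For bounded data at time $s$ we have $\Omega\le C\|\rho(s)\|_\infty$. By duality, Proposition \ref{p:modulus} gives $\|p_x-p_y\|_1\le W(r)^C(r/R)^{\alpha_*}$. For a sufficiently large $C'$ it follows that
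\[
\int\min\{p_x,p_y\}\ge\tfrac12\qquad\text{whenever }|x-y|\le r_*:=R\,W(R)^{-C'} .
\]
Consider the variance $V(x):=\int p_x(y')\,|\rho_\kappa(y',s)-\rho_\kappa(x,t)|^2\,dy'$. Insert $\rho_\kappa(y',s)$ between $\rho_\kappa(x,t)$ and $\rho_\kappa(y,t)$, and integrate in $y'$ against $\min\{p_x,p_y\}$. This gives
\begin{equation}\label{e:overlap}
|\rho_\kappa(x,t)-\rho_\kappa(y,t)|^2\le4V(x)+4V(y)\qquad(|x-y|\le r_*).
\end{equation}
Next, $V=P_{s,t}(\rho_\kappa(s)^2)-\rho_\kappa(t)^2$, and
\begin{equation}\label{e:square}
(\partial_t+u\cdot\nabla-\kappa\Delta)\rho_\kappa^2=-2\kappa|\nabla\rho_\kappa|^2 .
\end{equation}
Duhamel's formula yields the fluctuation-dissipation relation of Drivas and Eyink \cite{DE}: for bounded $\varphi$,
\begin{equation}\label{e:FDR}
\int\varphi V\,dx=2\kappa\int_s^t\!\!\int(P_{t',t}^*\varphi)\,|\nabla\rho_\kappa|^2\,dx\,dt' .
\end{equation}
Let $I$ be the left side of \eqref{e:diss}. With $\varphi=1$, \eqref{e:overlap} and \eqref{e:FDR} give
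\[
\|\rho_\kappa(\cdot+h,t)-\rho_\kappa(\cdot,t)\|_2^2\le16I\qquad\text{for }|h|\le r_* .
\]
Every translation of the torus is a sum of at most $C/r_*$ such steps. Since $\rho_\kappa(t)$ has zero mean, $\|\rho_\kappa(t)\|_2^2\le Cr_*^{-2}I$. By \eqref{e:energy}, $\|\rho_\kappa(s)\|_2^2\le Cr_*^{-2}I$, which is \eqref{e:diss}.

\subsection{Proof of (iii)}
Let $t>0$ be an endpoint of a block. Then $[0,t]$ is a finite union of consecutive blocks $B$. The propagator $P_{0,t}$ is the product of their propagators $G_B$, interlaced with compositions by the frames and their inverses. By Proposition \ref{p:limit}, $P_{0,t}$ converges in norm to an operator $P^0_{0,t}$, uniformly in the phases. Such times $t$ are dense in $[0,1]$.

For smooth $\rho_\ini$, the solutions are equicontinuous in $x$ by \eqref{e:holder}. They are then equicontinuous in $t$ as well, because $\E|X_s-x|\le C|t-s|^{1/2}$. So they converge uniformly. Since the propagators are contractions, convergence in $C([0,1];L^2)$ follows for all $L^2$ data. By \eqref{e:square}, the bounded measures $\kappa|\nabla\rho_\kappa|^2$ converge to
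\begin{equation}\label{e:D}
\cD=-\tfrac12\big(\partial_t\rho^2+\divr(u\rho^2)\big).
\end{equation}
By \eqref{e:smoothing}, the limit $\rho$ is continuous for $t>0$.

\subsection{Proof of (iv)}\label{ss:phases}

\noindent\emph{Step 1: the support of $\cD$.}
If $\nabla\rho=0$ in $E$, the transport equation shows that $\rho$ is locally constant in $E$. Then $\cD(E)=0$ by \eqref{e:D}.

Conversely, let $\cD(E)=0$ and $(x_0,t)\in E$. Choose $\varrho>0$ and $s<t$ such that $\overline{\Ball_{4\varrho}(x_0)}\times[s,t]\subset E$ and $(t-s)\|u\|_\infty\le\varrho$. Let $\varphi$ be the indicator function of $\Ball_{2\varrho}(x_0)$. Then $P^*_{t',t}\varphi\le1$, and $P^*_{t',t}\varphi\to0$ uniformly outside $\Ball_{4\varrho}(x_0)$ as $\kappa\to0$. So \eqref{e:FDR} gives $\int\varphi V\to0$. The radius $r_*$ does not depend on $\kappa$. Hence \eqref{e:overlap} shows that $\rho(\cdot,t)$ is constant near $x_0$.

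\medskip\noindent\emph{Step 2: choice of the phases.}
Let $f=\cos2\pi x_1$. The families of phases $z=(z_K)$ form a compact metrizable product space. Fix a block endpoint $t>0$ and a ball $D$. Let $\mathcal O_{t,D}$ be the set of $z$ for which $P^0_{0,t}[z]f$ is not constant on $D$. We show that this set is open and dense.

The field $u$ depends continuously on $z$ in the uniform norm. By Lemma \ref{l:stab}, $P_{0,t}[z]$ is continuous in $z$ for each $\kappa>0$. The same is true of the uniform limit $P^0_{0,t}[z]$. Thus $\mathcal O_{t,D}$ is open.

To prove density, fix any $z$ and any $J$. Divide $[0,t]$ into finitely many consecutive blocks $B$ of level at least $J$. Average $P^0_{0,t}f$ over independent uniform phases for the pulses strictly inside these blocks, keeping all other phases fixed. Call the result $\bar f$.

The frames of the blocks $B$ do not depend on the averaged phases, and they are real-analytic. The operators $G^0_B$ depend on disjoint sets of phases. We may compute $G^0_B$ with $a=\mathrm{Id}$. Then conjugating it by a translation only shifts its phases. So its average commutes with translations, and is therefore a bounded Fourier multiplier. Such multipliers preserve real-analyticity on $\T^d$. It follows that $\bar f$ is real-analytic.

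In the frame $\Phi$, by \eqref{e:range}, the drift moves trajectories by at most $2N_{q_0}\ell_{q_0}/\tau_{q_0}\le e^{Cq_0}\lambda_{q_0}^{-\beta}$ during $[0,1]$. For large $q_0$ this gives $\|(P^0_{0,t}f)\circ\Phi(\cdot,t)-f\|_\infty\le\frac12$ for all phases. So $\bar f$ is not constant, and by analyticity it is not constant on $D$. Hence some point of $\mathcal O_{t,D}$ agrees with $z$ on all pulses of order below $J$. This proves density. (Averaging over the phases of shears is used, for a different purpose, in \cite{LLT}.)

By Baire's theorem we can fix $z$ in the intersection of the sets $\mathcal O_{t,D}$, over all block endpoints $t>0$ and all rational balls $D$. This completes the definition of $u$.

\medskip\noindent\emph{Step 3: generic data.}
For a nonempty open set $E$, the data with $\nabla\rho=0$ in $E$ form a closed subspace of $L^2$. By Step 2 it does not contain $f$, so it is nowhere dense. Remove these subspaces for all $E$ in a countable base. What remains is a dense $G_\delta$ set. For its elements and every nonempty open $E$, Step 1 gives $\liminf\kappa\iint_E|\nabla\rho_\kappa|^2\ge\cD(E)>0$. Theorem \ref{t:main} is proved. \qed

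\section{Rigidity on the critical line}

We prove Theorem \ref{t:rigid}. This section is independent of the previous ones.

Take $\int_0^t(1+\|u\|_{C^\beta})\,dt'$ as a new time variable. We may then assume that $\|u(t)\|_{C^\beta}\le1$. By H\"older's inequality, $b(t):=\|\rho(t)\|_{C^\alpha}$ is square integrable in the new variable.

\medskip\noindent\emph{Step 1: one defect for all entropies.}
This step follows \cite{CET,DR}. Let the subscript $\ell$ denote convolution in $x$ with a nonnegative mollifier supported in $\Ball_\ell(0)$. Put $\tau_\ell:=(u\rho)_\ell-u_\ell\rho_\ell$. Then
\begin{equation}\label{e:moll}
\partial_t\rho_\ell+u_\ell\cdot\nabla\rho_\ell=-\divr\tau_\ell ,
\end{equation}
and the usual commutator bounds are
\[
|\tau_\ell|\le C\ell^{\alpha+\beta}b,\qquad |\divr\tau_\ell|\le C\ell^{\alpha+\beta-1}b=C\ell^{-\alpha}b,\qquad |\nabla\rho_\ell|\le C\ell^{\alpha-1}b .
\]
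So $D_\ell:=-\nabla\rho_\ell\cdot\tau_\ell$ satisfies $|D_\ell|\le Cb(t)^2$. Along a sequence $\ell\to0$, it converges weakly in $L^1_{x,t}$ to a function $D$.

Let $F\in C^2$ with $F''$ bounded. Multiplying \eqref{e:moll} by $F'(\rho_\ell)$ gives
\begin{equation}\label{e:chain}
\partial_tF(\rho_\ell)+\divr\big(u_\ell F(\rho_\ell)+F'(\rho_\ell)\tau_\ell\big)=-F''(\rho_\ell)D_\ell .
\end{equation}
Here $F'(\rho_\ell)\tau_\ell\to0$ in $L^1$, and $F''(\rho_\ell)\to F''(\rho)$ boundedly and almost everywhere. Therefore
\begin{equation}\label{e:renorm}
\partial_tF(\rho)+\divr\big(uF(\rho)\big)=-F''(\rho)\,D ,
\end{equation}
with the same $D$ for every $F$. We shall prove that $D\le0$ almost everywhere. Reversing time changes the sign of $D$ in \eqref{e:renorm}, so this implies $D=0$.

\medskip\noindent\emph{Step 2: Lebesgue points along the flow.}
Fix $L>2$ with $L-2\ge(L+1)^\beta$. For small $h>0$ put $\ell:=h^{1/(1-\beta)}$, so that $\ell^\alpha=\sqrt h$. For $z=(x_0,t_0)$, let $\gamma$ solve $\dot\gamma=u_\ell(\gamma,t)$ with $\gamma(t_0)=x_0$. Following the coarse flow in this way is a device of Isett \cite{Ise}. Define
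\[
Q_h(z):=\{(x,t):\ t_0\le t\le t_0+h,\ |x-\gamma(t)|\le L\ell\},\qquad
\omega_h(z):=\frac1{|Q_h(z)|}\iint_{Q_h(z)}|D-D(z)| .
\]
We extend $u$ and $D$ by zero past the final time. For fixed $y$ and $\sigma$, the map $z\mapsto(\gamma(t_0+\sigma)+y,\,t_0+\sigma)$ preserves measure. So averaging over $Q_h(z)$ is a contraction on $L^1$. Approximating $D$ by continuous functions, we get $\omega_h\to0$ in $L^1$. Hence $\omega_h(z)\to0$ for almost every $z$, along a sequence $h\to0$.

Suppose that $D>0$ on a set of positive measure. Choose an interior point $z$ such that $D_0:=D(z)>0$, $\omega_h(z)\to0$, and $t_0$ is a Lebesgue point of $b$. Put $b_0:=b(t_0)+1$ and
\[
G:=\{t\in[t_0,t_0+h]:\ b(t)\le b_0\}.
\]
For small $h$ we have $|G|\ge\frac9{10}h$ and $\int_{t_0}^{t_0+h}b\le b_0h$. By \eqref{e:moll}, the value $\rho_\ell(\gamma(t),t)$ differs from $\rho_0:=\rho_\ell(x_0,t_0)$ by at most $C\ell^{-\alpha}b_0h=Cb_0\sqrt h$. Therefore
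\begin{equation}\label{e:osc}
|\rho(x,t)-\rho_0|\le A\sqrt h\qquad\text{for }(x,t)\in Q_h(z),\ t\in G,
\end{equation}
where $A=Cb_0$ does not depend on $h$.

\medskip\noindent\emph{Step 3: an exponential entropy.}
Let $\varrho(t):=\ell\big(L-(L-2)(t-t_0)/h\big)$ and
\[
\varphi(x,t):=\min\big\{1,\ \ell^{-1}(\varrho(t)-|x-\gamma(t)|)_+\big\}.
\]
For $t_0\le t\le t_0+h$, the function $\varphi$ is supported in $Q_h(z)$ and equals $1$ on $\Ball_\ell(\gamma(t))$. On its support,
\[
|u-\dot\gamma|\le(L+1)^\beta\ell^\beta\le(L-2)\ell^\beta=-\dot\varrho .
\]
Hence $\partial_t\varphi+u\cdot\nabla\varphi\le0$.

Fix $\lambda>0$. Let $H(\zeta)=e^{\lambda\zeta}$ on $[-1,1]$, continued outside by its second order Taylor polynomials at $\pm1$. Then $H$ is positive, convex and $C^2$, and $H''$ is bounded. Put
\[
F(\rho):=H\Big(\frac{\rho-\rho_0}{A\sqrt h}\Big),\qquad y(t):=\ell^{-d}\int F(\rho)\,\varphi\,dx .
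\]
By \eqref{e:osc}, for $t\in G$ we have $F''(\rho)=\lambda^2A^{-2}h^{-1}F(\rho)$ on the support of $\varphi$, and
\begin{equation}\label{e:ybounds}
ce^{-\lambda}\le y(t)\le Ce^{\lambda}.
\end{equation}
At all other times $F''(\rho)\ge0$. By \eqref{e:renorm}, $y$ agrees almost everywhere with an absolutely continuous function. Writing $D=D_0+(D-D_0)$, we obtain
\[
y'\le-\frac{\lambda^2D_0}{A^2h}\,\mathbf 1_G\,y+g,\qquad g\ge0,\qquad \int_{t_0}^{t_0+h}g\,dt\le C_\lambda A^{-2}\omega_h(z).
\]
Choose $t_1<t_2$ in $G$, outside the exceptional null set, with $|G\cap[t_1,t_2]|\ge h/2$. Gronwall's inequality and \eqref{e:ybounds} give
\[
ce^{-\lambda}\le y(t_2)\le C\exp\Big(\lambda-\frac{\lambda^2D_0}{2A^2}\Big)+C_\lambda A^{-2}\omega_h(z).
\]
The constants $c$, $C$ and $A$ do not depend on $h$ or $\lambda$. Letting $h\to0$ and then $\lambda\to\infty$ yields a contradiction. Thus $D=0$.

\medskip\noindent\emph{Step 4: conclusion.}
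By \eqref{e:renorm}, $F(\rho)$ is a weak solution. For every $t$, \eqref{e:chain} with $F(\rho)=\rho^2$ gives
\[
\|\rho_\ell(t)\|_2^2-\|\rho_\ell(0)\|_2^2=-2\int_0^t\!\!\int D_\ell\ \longrightarrow\ 0
\]
along the sequence of Step 1. This proves (i).

For (ii), the solutions $\rho_{\kappa_n}$ are bounded in $L^\infty_tL^2_x$, and by the equation they are equicontinuous with values in $H^{-2}$. So every subsequence has a further subsequence that converges weakly in $L^2$ at every time. The limit $\rho$ is a weakly continuous solution of the transport equation with datum $\rho_\ini$. By Fatou's lemma it belongs to $L^m_tC^\alpha_x$. By (i),
\[
\liminf\|\rho_{\kappa_n}(1)\|_2\ge\|\rho(1)\|_2=\|\rho_\ini\|_2 .
\]
The energy inequality now forces the dissipation to tend to zero. \qed

\begin{proof}[Proof of Corollary \ref{c:iff}]
If $2\alpha+\beta<1$, apply Theorem \ref{t:main} to any nonzero smooth datum with zero mean. If $2\alpha+\beta\ge1$, then $C^\alpha\subset C^{(1-\beta)/2}$, and Theorem \ref{t:rigid}(ii) applies.
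\end{proof}

\begin{thebibliography}{99}

\bibitem{ABK} S.~Armstrong, A.~Bou-Rabee and T.~Kuusi, \emph{Superdiffusion and anomalous regularization in self-similar random incompressible flows}, arXiv:2601.22142.

\bibitem{AV} S.~Armstrong and V.~Vicol, \emph{Anomalous diffusion by fractal homogenization}, Ann. PDE 11 (2025).

\bibitem{BSW23} J.~Burczak, L.~Sz\'ekelyhidi Jr. and B.~Wu, \emph{Anomalous dissipation and Euler flows}, arXiv:2310.02934.

\bibitem{BSW26} J.~Burczak, L.~Sz\'ekelyhidi Jr. and B.~Wu, \emph{Scalar anomalous dissipation and optimal regularity via iterated homogenization}, arXiv:2604.13912.

\bibitem{CCS} M.~Colombo, G.~Crippa and M.~Sorella, \emph{Anomalous dissipation and lack of selection in the Obukhov--Corrsin theory of scalar turbulence}, Ann. PDE 9 (2023), 21.

\bibitem{CET} P.~Constantin, W.~E and E.~S. Titi, \emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. 165 (1994), 207--209.

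\bibitem{Cor} S.~Corrsin, \emph{On the spectrum of isotropic temperature fluctuations in an isotropic turbulence}, J. Appl. Phys. 22 (1951), 469--473.

\bibitem{DL} C.~De Lellis, \emph{An Obukhov--Corrsin--Yaglom law for a kinematic model of turbulence}, arXiv:2611.07076.

\bibitem{DEIJ} T.~D. Drivas, T.~M. Elgindi, G.~Iyer and I.-J. Jeong, \emph{Anomalous dissipation in passive scalar transport}, Arch. Ration. Mech. Anal. 243 (2022), 1151--1180.

\bibitem{DE} T.~D. Drivas and G.~L. Eyink, \emph{A Lagrangian fluctuation--dissipation relation for scalar turbulence. Part I}, J. Fluid Mech. 829 (2017), 153--189.

\bibitem{DR} J.~Duchon and R.~Robert, \emph{Inertial energy dissipation for weak solutions of incompressible Euler and Navier--Stokes equations}, Nonlinearity 13 (2000), 249--255.

\bibitem{EL} T.~M. Elgindi and K.~Liss, \emph{Norm growth, non-uniqueness, and anomalous dissipation in passive scalars}, Arch. Ration. Mech. Anal. 248 (2024).

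\bibitem{FM} C.~Fefferman and S.~Mayboroda, \emph{Richardson dispersion and anomalous dissipation for the random velocity model with controlled sweeping}, arXiv:2611.07694.

\bibitem{HCR1} E.~Hess-Childs and K.~Rowan, \emph{A universal total anomalous dissipator}, arXiv:2501.18526.

\bibitem{HCR2} E.~Hess-Childs and K.~Rowan, \emph{Turbulent and intermittent phenomena in a universal total anomalous dissipator}, arXiv:2508.00115.

\bibitem{Ise} P.~Isett, \emph{Regularity in time along the coarse scale flow for the incompressible Euler equations}, arXiv:1307.0565.

\bibitem{Lie} G.~M. Lieberman, \emph{Second order parabolic differential equations}, World Scientific, 1996.

\bibitem{LLT} K.~L. Liss, K.~Luan and C.~Tan, \emph{Sharpness of the Osgood threshold for anomalous dissipation and non-uniqueness in passive scalar transport}, arXiv:2611.24784.

\bibitem{Obu} A.~M. Obukhov, \emph{Structure of the temperature field in a turbulent flow}, Izv. Akad. Nauk SSSR Ser. Geogr. Geofiz. 13 (1949), 58--69.

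\bibitem{RW} A.~B. Rechester and R.~B. White, \emph{Calculation of turbulent diffusion for the Chirikov--Taylor model}, Phys. Rev. Lett. 44 (1980), 1586--1589.

\bibitem{Row} K.~Rowan, \emph{The Obukhov--Corrsin spectrum of passive scalar turbulence through anomalous regularization}, arXiv:2512.02853.

\bibitem{SV} D.~W. Stroock and S.~R.~S. Varadhan, \emph{Multidimensional diffusion processes}, Springer, 1979.

\end{thebibliography}

\end{document}
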